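\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\rk}{rk}
\newcommand{\D}{\mathbf D}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}

\title{Constructibility of Exceptional Collections on Rational Surfaces with an Integral Anticanonical Curve.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
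Let $S$ be a smooth complex projective rational surface with a reduced irreducible anticanonical curve. The first part of the paper shows that superrigid bundles on $S$ have exceptional filtrations, whatever the sign of $K_S^2$. The second part turns superrigid complexes into bundles by spherical twists. The third part proves that every exceptional collection in the derived category of $S$ is contained in a full one, obtained by mutations from a fixed full collection. Nothing is assumed about $K_S^2$, the ranks of the objects, or the $(-2)$-curves.
\end{abstract}

\section*{Introduction.}

An exceptional collection is \emph{constructible} if it is a subcollection of a mutation of a fixed full exceptional collection. Kuleshov and Orlov \cite{KO} proved that all exceptional collections on del Pezzo surfaces are constructible. Kuleshov \cite[Theorem 3.1.8]{K} proved this for collections of bundles on surfaces where $|-K_S|$ has no fixed components and $K_S^2>0$, excluding line bundles when $K_S^2=1$.

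Ishii, Okawa and Uehara \cite{IOU} conjectured constructibility for collections of arbitrary complexes on weak del Pezzo surfaces, and proved it for the Hirzebruch surface $\mathbb F_2$. For $K_S^2\le0$ the results we know concern collections of maximal length. Krah \cite{Kr1} treated such collections of line bundles on the plane blown up in nine very general points. Borisov and Kemboi \cite{BK} excluded phantoms on blow-ups at very general points of a smooth cubic, so collections of maximal length are full there. These results do not say whether a shorter collection, even a single exceptional bundle, can be completed.

We prove that \emph{on a rational surface with a reduced irreducible anticanonical curve, every exceptional collection of complexes is constructible} (Theorem \ref{main}). This class contains all the rational surfaces without fixed anticanonical components, including the case $K_S^2=0$ left open in \cite{K}. It also contains the blow-ups of the plane at any number of smooth points of an irreducible cubic, infinitely near points allowed. We show in addition that every exceptional object on such a surface becomes a bundle, or a line bundle on a $(-1)$-curve, after spherical twists and a shift (Theorem \ref{untwist}). Some hypothesis on the surface is necessary: the plane blown up in ten general points carries a non-full exceptional collection of maximal length \cite{Kr2}. We do not treat reducible anticanonical curves.

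We keep the plan of \cite{KO,K}, which encodes a collection by a superrigid bundle and then blows down a $(-1)$-curve. Those papers rely on stability with respect to $-K_S$, which is not available when $-K_S$ is not nef. Its place is taken by the cuts of Section 1.3, which are defined by means of the bundle itself.

The second part deals with complexes. Shortening a complex by spherical twists is the method of \cite{IU,IOU,BDL,HW}. The new difficulty is that the $(-2)$-curves may span an indefinite lattice. We minimize a divisor after making it orthogonal to a negative definite set of curves. This device was suggested by the harmonic heights of \cite{OA}, although no result of that paper is used.

\section*{Notations.}

Throughout, $S$ is a smooth projective rational surface over $\CC$, and $E\in|-K_S|$ is a reduced irreducible curve. We write $\D(S)$ for the bounded derived category, $\cH^k$ for cohomology sheaves, and $X|_E$ for the derived restriction. We constantly use Serre duality and the restriction triangle:
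\[
\Hom^i(X,Y)^*\cong\Hom^{2-i}(Y,X(-E)),
\]
\[
\RHom(X,Y(-E))\to\RHom(X,Y)\to\RHom_E(X|_E,Y|_E).
\]
An object $X$ is \emph{rigid} if $\Hom^1(X,X)=0$, and \emph{superrigid} if $\Hom^i(X,X)=0$ for all $i\ne0$. In an exceptional collection $(G_1,\dots,G_k)$ we have $\RHom(G_j,G_i)=0$ for $j>i$. A \emph{mutation} is any sequence of elementary mutations and shifts of members. For a nef divisor $H$, the extreme Harder--Narasimhan slopes of a torsion free sheaf are denoted by $\mu_H^+$ and $\mu_H^-$.

\emph{Mukai's lemma} \cite[Lemma 2.1.4]{K} refers to two facts. A rigid torsion free sheaf is locally free. If $0\to G\to F\to Q\to0$ is an exact sequence of sheaves, $F$ is rigid and $\Hom(G,Q)=\Ext^2(Q,G)=0$, then $G$ and $Q$ are rigid.

\section{Superrigid Bundles.}

\subsection{Sorted Collections.}

If $G$ is exceptional, the restriction triangle shows that $G|_E$ is spherical. By \cite[Proposition 4.13]{BuK}, a spherical object on $E$ is a shift of a stable bundle or of the structure sheaf of a smooth point. We always shift $G$ so that $G|_E$ is a sheaf, and denote the slope of this sheaf by $\nu(G)\in\mathbb Q\cup\{\infty\}$.

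For an exceptional pair $(G,G')$ we have $\RHom(G,G')=\RHom_E(G|_E,G'|_E)$. This complex is nonzero and lies in degree $0$ if $\nu(G)<\nu(G')$, and is nonzero and lies in degree $1$ if $\nu(G)>\nu(G')$. It equals $\CC\oplus\CC[-1]$ if $G|_E\cong G'|_E$, and vanishes in the remaining case.

A collection $\sigma=(G_1,\dots,G_k)$ is \emph{sorted} if $\nu(G_1)\le\dots\le\nu(G_k)$. An object $X$ is \emph{filtered by} $\sigma$ if there are maps $0=X_{k+1}\to X_k\to\dots\to X_1=X$ with $\Cone(X_{j+1}\to X_j)\cong G_j^{\oplus x_j}$ and all $x_j>0$. The next two lemmas adapt \cite[2.5.1, 3.3.2, 3.4.1, 3.5.4]{K}; see also \cite{HP2}.

\begin{lem}\label{sort}
Every exceptional collection has a sorted mutation whose members are iterated extensions of the original ones. For every sorted collection $\sigma$ there is a superrigid object filtered by $\sigma$ whose direct summands generate $\langle\sigma\rangle$.
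\end{lem}

\begin{proof}
A pair $(G,G')$ with $\nu(G)>\nu(G')$ mutates to $(L,G)$, where $L$ is an extension of a power of $G$ by $G'$. Thus $\nu(L)\le\nu(G)$. Take the members one at a time and move each to the left in this way until it is in place. This proves the first assertion.

Suppose $X'$ has been constructed for $(G_2,\dots,G_k)$. Let $X'^{\oplus a}\to N\to G_1$ be the extension given by a basis of $\Hom^1(G_1,X')$. Then $\Hom^1$ vanishes on the pairs $(N,X')$, $(N,G_1)$ and $(X',N)$. Hence $X'\oplus N$ is rigid. It is superrigid because morphisms between members have degree $0$ or $1$.
\end{proof}

\begin{lem}\label{resort}
Let a rigid bundle $F$ be filtered by a collection $\sigma$. Suppose every member of $\sigma$ is a bundle or is $\cO_e(-1)$, for a fixed $(-1)$-curve $e$. Then $F$ is filtered by a sorted collection of bundles which is a subcollection of a mutation of $\sigma$.
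\end{lem}

\begin{proof}
We use induction on $\sum x_j$. If $\sigma$ is sorted, it does not contain $\cO_e(-1)$, since this member would be the last one and hence a subsheaf of $F$.

Suppose $\nu(G_j)>\nu(G_{j+1})$, and put $N=F_j/F_{j+2}$. There is no $\Ext^2$ between members, so $\Ext^1(F,F)$ surjects onto $\Ext^1(F_j,F/F_{j+2})=\Ext^1(N,N)$. Thus $N$ is rigid. The extensions of powers of $G_j$ by powers of $G_{j+1}$ form the category of representations of a generalized Kronecker quiver. Hence $N=P^{\oplus a}\oplus P'^{\oplus a'}$, where $(P,P')$ is a mutation of $(G_j,G_{j+1})$ lying in this category \cite{CB}. Being rigid, the representation $N$ is not semisimple. So $a+a'<x_j+x_{j+1}$.

If $G_j$ is a bundle, so are $P$ and $P'$. If $G_j=\cO_e(-1)$, then $G_{j+1}|_e$ is trivial. An extension is then given by a map $\cO_e(-1)^{\oplus x}\to G_{j+1}^{\oplus y}(e)|_e$ between sums of copies of $\cO_e(-1)$. The kernel of this map is the torsion of the extension, and it splits off. So each of $P,P'$ is a bundle or $\cO_e(-1)$. Replace $(G_j,G_{j+1})$ by $(P,P')$, omit a member of multiplicity zero, and apply the induction hypothesis.
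\end{proof}

\subsection{Uniqueness of the Exceptional Filtration.}

Let $W$ be a stable bundle on $E$. Its iterated self-extensions form a category equivalent to that of finite length $\CC[[t]]$-modules. Let $W_m$ correspond to $\CC[t]/t^m$.

\begin{lem}\label{unique}
Let a superrigid bundle $F$ be filtered by a sorted collection of bundles $\tau$.

a) Every member of $\tau$ embeds in $F$ and receives a generically surjective map from $F$.

b) The set of members of $\tau$ is determined by $F$.

c) The number of members restricting to $W$ is the largest $m$ such that $W_m$ is a direct summand of $F|_E$.
\end{lem}

\begin{proof}
a) There is no $\Ext^1$ between members with different restrictions. So $F=\bigoplus F_W$, where $F_W$ is filtered by the members restricting to $W$. The first of these is a quotient of $F_W$ and the last is a subsheaf. Each maps to every later one by a map which is invertible on $E$, hence generically invertible.

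b) Let $\tau'$ be a second such collection, and let $G,G'\in\tau\cup\tau'$. Since $\Hom(F,F(-E))=0$, part a) gives $\Hom(G,G'(-E))=0$. So a nonzero map $G\to G'$ is nonzero on $E$. Put $\gamma(G)=(\nu(G),c_1(G)\cdot H)$ with $H$ ample, and use the lexicographic order. It follows that a nonzero map $G\to G'$ is an isomorphism unless $\gamma(G)<\gamma(G')$.

By exchanging orthogonal neighbours we can order both collections by $\gamma$. For each $\gamma_0$, the members with $\gamma\ge\gamma_0$ then form the same subsheaf of $F$ in both filtrations. The graded piece at $\gamma_0$ is a direct sum of the members with $\gamma=\gamma_0$, so these members agree.

c) For direct summands $N,N'$ of $F_W$, superrigidity gives
\[
\Hom(N,N')=\Hom(N|_E,N'|_E),
\]
and this space has dimension $\chi(N,N')$. Let $N$ be indecomposable. Then $N|_E\cong W_m$ for some $m$. The members $G_j$ restricting to $W$ are orthonormal for $\chi$. Writing $[N]=\sum y_j[G_j]$, we get $\sum y_j=m=\sum y_j^2$. So $[N]$ is the sum of a set of $m$ members. For two indecomposable summands the corresponding sets have $\chi(N,N')=\min(m,m')$ common elements. Hence these sets are nested, and the largest contains every $G_j$.
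\end{proof}

We write $\tau(F)$ for this collection. It is defined up to exchanges of orthogonal neighbours, which are mutations.

\subsection{Cuts and Existence of the Filtration.}

A \emph{cut} of a superrigid bundle $F$ is an exact sequence $0\to G\to F\to Q\to0$, with $Q$ torsion free, such that
\[
\Hom(G,Q)=\Hom(G,F(-E))=\Hom(F,Q(-E))=0 .
\]

\begin{lem}\label{cut}
In a cut, $G$ and $Q$ are superrigid bundles. If $\tau(G)$ and $\tau(Q)$ exist, then $(\tau(Q),\tau(G))$ is an exceptional collection, and it filters $F$.
\end{lem}

\begin{proof}
By duality $\Ext^2(F,G)=\Ext^2(Q,F)=0$. Hence $\Ext^1(F,Q)=\Ext^1(G,F)=0$. Since $\Ext^2$ is right exact, it also vanishes on $(G,G)$, $(Q,Q)$ and $(G,Q)$. The exact sequence $\Ext^1(F,Q)\to\Ext^1(G,Q)\to\Ext^2(Q,Q)$ now shows that $\RHom(G,Q)=0$. Therefore $\Ext^1(G,G)=\Ext^1(G,F)=0$ and $\Ext^1(Q,Q)=\Ext^1(F,Q)=0$. Both sheaves are locally free by Mukai's lemma.

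Let $P\in\tau(G)$ and $P'\in\tau(Q)$. By Lemma \ref{unique}a), the vanishing of $\Hom(G,Q)$ and $\Hom(Q,G(-E))$ gives $\Hom(P,P')=\Ext^2(P,P')=0$. So $\chi(P,P')\le0$. A combination of all these numbers with positive coefficients equals $\chi(G,Q)=0$. Hence $\RHom(P,P')=0$.
\end{proof}

\begin{lem}\label{slopecut}
Let $H$ be nef with $d=H\cdot E>0$, and let $\lambda\ge\mu_H^+(F)-d$. Then $F$ has a cut such that $\mu_H^+(Q)\le\lambda$ and
\[
\mu_H^-(G)>\lambda\qquad\text{or}\qquad\mu_H^-(G)\ge\mu_H^-(F)+d .
\]
Conditions on a zero sheaf are void.
\end{lem}

\begin{proof}
Let $\cF$ be the class of torsion free sheaves $Q$ with $\mu_H^+(Q)\le\lambda$ and $\Hom(F(E),Q)=0$. It is closed under subsheaves and extensions. It contains $F(-E)$, because $\Hom(F,F(-2E))\subset\Hom(F,F(-E))=0$. Let $Q=F/G$ be a quotient in $\cF$ of maximal rank. Then $\Hom(G,\cF)=0$, so we have a cut. The last Harder--Narasimhan factor of $G$ is not in $\cF$. So either its slope exceeds $\lambda$, or it receives a nonzero map from $F(E)$.
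\end{proof}

\begin{thm}\label{exist}
Every superrigid bundle $F$ on $S$ is filtered by a sorted exceptional collection of bundles.
\end{thm}

\begin{proof}
If $F$ has a cut with $G\ne0$ and $Q\ne0$, the theorem follows from Lemmas \ref{cut} and \ref{resort} by induction on the rank. Let $H$ be ample. If $F$ is not $\mu_H$-semistable, Lemma \ref{slopecut} with $\lambda=\max(\mu_H^-(F),\mu_H^+(F)-d)$ gives such a cut.

Let $F$ be $\mu_H$-semistable. Choose a Gieseker stable quotient $P$ of $F$ with minimal reduced Hilbert polynomial. Let $Q=F/G$ have maximal rank among the quotients which are iterated extensions of $P$. A nonzero map $G\to P$ would be surjective by stability, so $\Hom(G,Q)=0$. The other two conditions for a cut follow by comparing slopes. If $G=0$, then $\Ext^2(P,P)=0$ shows that $\Ext^1(F,F)$ surjects onto $\Ext^1(P,P)$. In that case $P$ is an exceptional bundle and $F$ is a power of $P$.
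\end{proof}

\section{Superrigid Complexes.}

\subsection{Spherical Twists.}

Call an object or a curve \emph{interior} if its support is disjoint from $E$. By adjunction, the interior curves with negative square are exactly the $(-2)$-curves. Let $\Gamma$ be the group generated by the spherical twists
\[
T_{C,a}(Y)=\Cone\bigl(\RHom(\cO_C(a),Y)\otimes\cO_C(a)\to Y\bigr),
\]
where $C$ is a $(-2)$-curve and $a\in\mathbb Z$. The twist $T_{C,a}$ changes nothing outside $C$. The derived dual $X\mapsto X^\vee$ normalizes $\Gamma$ \cite[\S2]{IOU}. The aim of this part is the following theorem.

\begin{thm}\label{untwist}
a) If $X$ is superrigid and $X|_E$ is a bundle, then $\beta X$ is a bundle for some $\beta\in\Gamma$.

b) If $X$ is exceptional of rank zero, then $\beta X$ is a line bundle on a $(-1)$-curve for some $\beta\in\Gamma$.
\end{thm}

Let $X$ be superrigid, with $X|_E$ a sheaf. Since $\Hom(X,X(-E))=0$, endomorphisms of $X$ are determined by their restrictions to $E$. Therefore
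\begin{equation}\label{star}
\text{every map $X\to X[k]$ which factors through an interior object is zero.}
\end{equation}
The sheaves $\cH^k(X)$ with $k\ne0$ are interior. If $X|_E$ is a bundle, then $\tors\cH^0(X)$ is interior too.

In the spectral sequence $\bigoplus_k\Ext^i(\cH^k,\cH^{k+j})\Rightarrow\Hom^{i+j}(X,X)$ the column $i=1$ survives. So every $\cH^k(X)$ is rigid. By Mukai's lemma, its quotient by torsion is locally free. The same lemma shows that it has no zero-dimensional subsheaves, since a nonzero zero-dimensional sheaf $P$ has $\chi(P,P)=0$ and is not rigid.

\begin{lem}\label{twist}
For a sheaf $Y$ we have $T_{C,a}Y\in\D^{[-1,1]}$. The cohomology in degree $-1$ vanishes if $\Hom(\cO_C(a+1),Y)=0$. The cohomology in degree $1$ vanishes if $\Hom(Y,\cO_C(a))=0$.
\end{lem}

\begin{proof}
We have $\cH^1=\Hom(Y,\cO_C(a))^*\otimes\cO_C(a)$, and $\cH^{-1}$ is the kernel of the evaluation map $\Hom(\cO_C(a),Y)\otimes\cO_C(a)\to Y$. If $\Hom(\cO_C(a+1),Y)=0$, the image of this map is a power of $\cO_C(a)$. Hence the map is injective.
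\end{proof}

\begin{prop}\label{top}
Let $X\in\D^{[p,q]}$ be superrigid, with $X|_E$ a sheaf. Suppose that $p<0$, or that $p=0$ and $X|_E$ is a bundle. Then there is $\beta\in\Gamma$ such that $\beta X\in\D^{[p,q]}$ and $\tors\cH^p(\beta X)=0$.
\end{prop}

\begin{proof}[Deduction of Theorem \ref{untwist}]
a) Applying the proposition repeatedly, we may assume that $X\in\D^{\ge0}$ and that $\cH^0(X)$ is locally free. The other cohomology sheaves are pure of dimension one, so $X^\vee\in\D^{\le0}$. Now apply the proposition repeatedly to $X^\vee$, with $q=0$. The result is a bundle, and so is its dual.

b) The same argument, with $X^\vee[1]$ in place of $X^\vee$, makes $X$ a pure one-dimensional sheaf. Its restriction to $E$ has length one. So its support cycle is $D=e+D'$, where $e$ is a curve with $e\cdot E=1$ and $D'$ is interior. Also $D^2=-\chi(X,X)=-1$.

Suppose $D\cdot C<0$ for a component $C$ of $D'$. Take the largest $a$ such that $\cO_C(a)$ embeds in $X$. By \eqref{star}, $\Hom(X,\cO_C(a))=0$. By Lemma \ref{twist}, $T_{C,a}X$ is a sheaf, and it has the smaller cycle $D+(D\cdot C)C$.

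So we may assume $D\cdot D'\ge0$, which gives $e^2+e\cdot D'\le-1$. By adjunction $e$ is a $(-1)$-curve disjoint from $D'$. Since $X$ is indecomposable, $D'=0$.
\end{proof}

The rest of this part proves Proposition \ref{top}.

\subsection{Tilted Hearts on a Negative Definite Configuration.}

Fix a negative definite set $J$ of $(-2)$-curves, possibly empty. Let $\D_J$ be the category of complexes supported on $J$, and let $\Lambda$ be the real span of $J$. We consider only those $b\in\Lambda$ for which $1$ and the numbers $b\cdot C$, $C\in J$, are linearly independent over $\mathbb Q$. The \emph{alcoves} of $\Lambda$ are cut out by the conditions $b\cdot\alpha\in\mathbb Z$, where $\alpha$ is a root. Put
\[
\chi_b(G)=\chi(G)-b\cdot c_1(G),\qquad G\in\D_J .
\]
Among the sheaves supported on $J$, let $\cT_b$ consist of those whose nonzero quotients all have $\chi_b>0$. Let $\cF_b$ consist of those whose nonzero subsheaves all have $\chi_b<0$. This is a torsion pair. Its tilt $\cA_b$ consists of the extensions of objects of $\cT_b$ by objects of $\cF_b[1]$. Every heart of a bounded t-structure contained in $\D_J^{[-1,0]}$ is a tilt of the category of sheaves. Therefore
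\begin{equation}\label{char}
\text{$\cA_b$ is the only such heart on whose nonzero objects $\chi_b>0$.}
\end{equation}

Fix an effective divisor $Z$ with support $J$ and $Z\cdot C<0$ for all $C\in J$. For any coherent sheaf $Y$ on $S$ we have $Y(-nZ)\otimes\cO_Z\in\cT_b$ for all large $n$. So all maps from $Y$ to $\cF_b$ factor through one sheaf $Y\otimes\cO_{nZ}$. Hence $Y$ has a largest quotient in $\cF_b$, and the kernel has no nonzero maps to $\cF_b$. Define
\begin{align*}
\D_b^{\ge k}&=\{Y\in\D^{\ge k}(S):\ \Hom(\cT_b,\cH^k(Y))=0\},\\
\D_b^{\le k}&=\{Y\in\D^{\le k}(S):\ \Hom(\cH^k(Y),\cF_b)=0\}.
\end{align*}
A sheaf is \emph{$b$-pure} if it lies in $\D_b^{\ge0}\cap\D_b^{\le0}$.

For $C\in J$ there is a unique $a$ with $\cO_C(a)\in\cF_b$ and $\cO_C(a+1)\in\cT_b$. We call $w=T_{C,a}$ a \emph{flop at $b$}. It acts on the parameters by the affine reflection $wc=c-\chi_c(\cO_C(a))\,C$, so that $\chi_{wc}\circ w=\chi_c$. A \emph{chain at $b$} is a composition of flops, each taken at the current image of $b$. Chains act on first Chern classes of torsion objects through the Weyl group of $J$, and every element of this group occurs.

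\begin{lem}\label{flop}
A chain $w$ at $b$ maps $\cA_b$ onto $\cA_{wb}$. It maps $\D_b^{\ge k}$ into $\D_{wb}^{\ge k}$, and $\D_b^{\le k}$ into $\D_{wb}^{\le k}$.
\end{lem}

\begin{proof}
We may assume that $w$ is a flop. Lemma \ref{twist} gives $w\cA_b\subset\D^{[-1,0]}$, so $w\cA_b=\cA_{wb}$ by \eqref{char}. It also gives $w\D_b^{\ge k}\subset\D^{\ge k}$ and $w\D_b^{\le k}\subset\D^{\le k}$. The remaining conditions can be written as $\Hom(\cA_b[-k],Y)=0$ and $\Hom(Y,\cA_b[-k-1])=0$, so they are preserved.
\end{proof}

\begin{lem}\label{length}
The heart $\cA_b$ has finite length and depends only on the alcove of $b$. Its simple objects are spherical, and each lies in $\cT_b$ or in $\cF_b[1]$. If $F[1]$ is simple, every proper quotient of the sheaf $F$ lies in $\cT_b$.
\end{lem}

\begin{proof}
By flops and by tensoring with the bundles $\cO(\pm C)$ we can move $b$ to any point of its affine Weyl orbit. So assume that $b\cdot C>0$ for all $C\in J$, and $b\cdot Z_i<1$ for the fundamental cycles $Z_i$ of the connected components of $J$. Consider the perverse coherent sheaves, for the contraction of $J$, which are supported on $J$. They form a finite length heart in $\D_J^{[-1,0]}$ with simple objects $\cO_C(-1)[1]$ and $\cO_{Z_i}$ \cite[Theorem A and \S3.5]{V}. These objects are spherical, and $\chi_b$ is positive on them. Now apply \eqref{char}. Finally, a nonzero proper quotient of $F$ in $\cF_b$ would give a nonzero proper quotient of $F[1]$ in $\cA_b$.
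\end{proof}

For another parameter $c$, let $\cU_c\subset\cA_b$ be the torsion class of objects whose nonzero quotients all have $\chi_c<0$. Let $\cB_c$ be the tilt of $\cA_b$ generated by $\cU_c^\perp$ and $\cU_c[-1]$; the function $\chi_c$ is positive on it. There is a chain $w$ at $b$ with $(wb-wc)\cdot C\ge0$ for all $C\in J$. Then $\chi_{wc}\ge\chi_{wb}$ on sheaves, and hence
\begin{equation}\label{straight}
\cT_{wb}\subset\cT_{wc},\qquad w\,\cU_c=(\cT_{wc}\cap\cF_{wb})[1],\qquad w\cB_c=\cA_{wc}.
\end{equation}
In particular, $\cU_c$ depends only on the alcove of $c$.

\begin{lem}\label{class}
Let $\cU\subset\cA_b$ be closed under quotients and extensions. If the set of $c$ with $\cU_c\subset\cU$ is bounded, then $\cU=\cU_c$ for some $c$.
\end{lem}

\begin{proof}
The set contains $b$ and meets finitely many alcoves. Choose $\cU_c\subset\cU$ maximal, and suppose there is a nonzero $A\in\cU\cap\cU_c^\perp$. Let $\Sigma$ be a simple quotient of $A$ in $\cB_c$. Then $\Sigma\in\cU_c^\perp$, and the cokernel of $A\to\Sigma$ in $\cA_b$ lies in $\cU_c$. So $\Sigma\in\cU$.

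The spherical twist in $\Sigma$ carries $\cB_c$ to its tilt generated by $\Sigma[-1]$ and the objects $B\in\cB_c$ with $\Hom(\Sigma,B)=0$. This is checked on simple objects, as in \cite{Br}. Thus for $c'=c-\chi_c(\Sigma)c_1(\Sigma)$ we have $\chi_{c'}(\Sigma)<0$, while $\chi_{c'}(B)>0$ for all such $B\ne0$. Taking $B$ in $\cU_c[-1]$ and in $\cU^\perp$, we get $\cU_c\subset\cU_{c'}\subset\cU$. The first inclusion is strict, since $\Sigma\notin\cU_{c'}^\perp$. This contradicts maximality.
\end{proof}

\subsection{A Minimal Counterexample.}

Suppose Proposition \ref{top} fails for $X$. Let $I$ be the set of curves in the support of $\tors\cH^p(X)$; they are interior. Consider all objects of $\D^{[p,q]}$ obtained from $X$ by twists along curves in $I$. For each of them $\tors\cH^p$ is a nonzero pure sheaf, whose cycle $D$ is supported on $I$.

For a negative definite $J\subset I$, let $D^J$ be the rational divisor which agrees with $D$ outside $J$ and is orthogonal to $J$. It is effective, and its denominators are bounded. Choose the object and $J$ so that the sum of the coefficients of $D^J$ is minimal and, subject to this, $|J|$ is minimal. Call this object $X$, and put $\Delta=D^J$.

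\begin{lem}\label{nef}
The divisor $\Delta$ is nef. Let $X'\in\D^{[p,q]}$ be obtained from $X$ by twists along curves in $J$, and let $D'$ be the cycle of $\tors\cH^p(X')$. Then $D'-\Delta$ lies in $\Lambda$ and has a positive coefficient at every $C\in J$.
\end{lem}

\begin{proof}
Suppose $\Delta\cdot C<0$. Then $C\in I\setminus J$. Let $\Delta_0$ be the part of $\Delta$ on the connected component of $J\cup\{C\}$ containing $C$. It meets every curve of this component nonpositively, and meets $C$ negatively. By Zariski's lemma $J\cup\{C\}$ is negative definite. The divisor $\Delta-D^{J\cup\{C\}}$ is nonzero, is supported on this set, and meets its curves nonpositively. So it is effective, which contradicts minimality.

Next, $D'^J=\Delta$. Suppose the coefficient $n$ of $\Delta-D'$ at some $C\in J$ is nonnegative. Then $\Delta-D'^{J\setminus\{C\}}=(nC)^{J\setminus\{C\}}$ is effective. So the pair $(X',J\setminus\{C\})$ contradicts our choice.
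\end{proof}

From now on we freely replace $X$ by any such $X'$. For the rest of this section, suppose that $X\in\D_b^{\ge p}\cap\D_b^{\le q}$. For a chain $w$ at $b$ put
\[
M_w=\tors\cH^p(wX),\qquad M=\tors\cH^p(X).
\]
By Lemma \ref{flop}, Lemma \ref{nef} applies to $wX$, and $\Hom(\cT_{wb},M_w)=0$.

An \emph{average} is a class $m=\sum\lambda_w[w^{-1}M_w]$ with $c_1(m)=\Delta$, where the sum is finite, $\lambda_w>0$ and $\sum\lambda_w=1$. \emph{Every chain occurs in some average.} Indeed, put $n_w=c_1(w^{-1}M_w)-\Delta\in\Lambda$. For a nonzero $v\in\Lambda$, choose $w$ whose linear part sends $v$ to a vector meeting all $C\in J$ nonnegatively. Then $v\cdot n_w>0$ by Lemma \ref{nef}. So the $n_w$ generate $\Lambda$ as a convex cone, and the claim follows.

By Riemann--Roch, for every object $Y$ and every average $m$,
\begin{equation}\label{RR}
\sum\lambda_w\,\chi(wY,M_w)=\chi(Y,m)=\rk(Y)\chi(m)-c_1(Y)\cdot\Delta .
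\end{equation}
This number is nonpositive for torsion sheaves, and zero for sheaves supported on $J$.

\begin{lem}\label{sign}
Let $Y$ be a $b$-pure sheaf such that $V=Y/\tors Y$ is locally free and $\Hom(wY,M_w)=0$ for all $w$. Then $\chi(Y,m)\le\chi(V,m)\le0$ for every average $m$.
\end{lem}

\begin{proof}
The first inequality follows from \eqref{RR}. Choose $n_0$ such that $V(nZ)|_Z\in\cF_b$ for $n>n_0$. Let $V^+/V$ be the largest subsheaf of $V(n_0Z)/V$ lying in $\cT_b$. Then $V^+$ is $b$-pure and torsion free. For $G\in\cT_b$ we have
\[
\Ext^1(G,V^+)=\varinjlim\Hom(G,V(nZ)/V^+)=0 .
\]
Thus $\Hom^j(\cA_b,V^+)=0$ for $j\le1$. Hence each sheaf $wV^+$ has no subsheaves supported on $J$, and is torsion free. By duality $\Ext^2(wV^+,M_w)=0$.

The cone of $Y\to V^+$ lies in $\D_b^{\le0}$. So the cokernel of $wY\to wV^+$, which is supported on $J$, lies in $\cT_{wb}$. Therefore $\Hom(wV^+,M_w)=0$. We conclude that $\chi(V,m)=\chi(V^+,m)\le0$.
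\end{proof}

\begin{lem}\label{vanish}
Let $l>p$, and let $X''\to X'\to X$ be maps with $X'',X'\in\D_b^{\le l}$. Assume that $\cH^l(X'')$ is supported on $J$, that $\cH^l(X')$ is torsion if $p=0$, and that
\[
\RHom(w\Cone(X'\to X),M_w)=0\quad\text{for all }w .
\]
Put $N=\Cone(X''\to X')[l]$. Then $\Hom^j(wN,M_w)=0$ for $j\le1$ and all $w$. If moreover $N$ is a $b$-pure sheaf and $N/\tors N$ is locally free, then $\RHom(wN,M_w)=0$ for all $w$.
\end{lem}

\begin{proof}
Chains preserve the hypotheses of the first assertion, so we prove it for $w=\mathrm{id}$. Let $j\le1$. Since $\cH^l(X'')\in\cT_b$, we have $\Hom(X'',M[j-l-1])=0$. Hence
\[
\Hom^j(N,M)\subset\Hom(X',M[j-l])=\Hom(X,M[j-l]).
\]
Let $R=\Cone(M\to X[p])$. By \eqref{star}, every map $X\to M[j-l]$ factors through $R[j-l-1]$. Now $R\in\D^{\ge0}$, and $\cH^0(R)$ is zero if $p<0$ and torsion free if $p=0$. So $\Hom(X',R[j-l-1])=0$, which proves the first assertion.

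Under the additional hypotheses, $\chi(wN,M_w)=\dim\Ext^2(wN,M_w)\ge0$. By Lemma \ref{sign} and \eqref{RR}, all these numbers vanish.
\end{proof}

The next lemma handles the cohomology sheaf of positive rank.

\begin{lem}\label{last}
There is no rigid $b$-pure sheaf $Y$ such that $\tors(wY)\cong M_w$ and $\Hom(wY,M_w)=0$ for all $w$.
\end{lem}

\begin{proof}
Take such a sheaf of minimal rank. The rank is positive, because $M\ne0$. The sheaves $V_w=wY/M_w$ are locally free by Mukai's lemma.

Adding an effective rational divisor on $J$ to an ample one, we get a nef divisor $H$ orthogonal to $J$, with $H\cdot E>0$. We use the lexicographic slope $(\mu_\Delta,\mu_H)$. It is not affected by modifications along $J$, and it drops under tensoring with $\cO(-E)$. Let $P_w\subset V_w$ be the maximal destabilizing subsheaf, $G_w\subset wY$ its preimage, and $Q_w=wY/G_w$. These sheaves do not depend on $w$ outside $J$. We omit the index when $w=\mathrm{id}$.

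By slopes, $\Hom(G_w,Q_w)=\Hom(G_w,P_w(-E))=0$. Hence $G_w$ is rigid by Mukai's lemma, and
\begin{equation}\label{ext}
\Ext^1(G_w,M_w)\subset\Ext^1(G_w,G_w(-E))=0 .
\end{equation}
For a sheaf $N$, let $N^\flat$ denote the sum of its indecomposable summands which are not interior.

\emph{Step 1: $w(G^\flat)\cong G_w^\flat$.} Let $F=G/G'$ be the largest quotient of $G$ in $\cF_b$, and put $Q'=Y/G'$. The torsion of $Q'$ is $F$, and both $G'$ and $Q'$ are $b$-pure. By Lemma \ref{flop}, $wG'$ is a subsheaf of $wY$ with quotient $wQ'$, and both are $wb$-pure. It agrees with $G_w$ outside $J$. So $wG'$ is the kernel of the map from $G_w$ to its largest quotient in $\cF_{wb}$. It therefore suffices to prove $G^\flat\cong G'^\flat$, since the same proof applies to $wY$.

Let $\eta\in\Ext^1(Q',G')$ be the class of $Y$. Then $\zeta=\eta|_F$ is the class of $G$. Let $s$ be the equation of $E$. We have $\Hom(G',Q)=0$ by slopes, so $\Ext^2(Q,G'(-E))=0$. As $F$ is interior, it follows that $\zeta=s\xi|_F$ for some $\xi\in\Ext^1(Q',G'(-E))$.

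The image of $\xi$ in $\Ext^1(Y,Y(-E))$ vanishes, since this group is zero. So the pullback of $\xi$ to $Y$ is $\eta\circ h$ for some $h\colon Y\to Q'(-E)$. Since $\Hom(G',Q'(-E))=0$, the map $h$ descends to $f_0\colon Q'\to Q'(-E)$. Then $\xi=\eta f_0+g_0\eta$ for some $g_0\colon G'\to G'(-E)$. The endomorphisms $f=sf_0$ and $g=sg_0$ vanish on $E$, and
\[
(1-g)\zeta=\zeta\circ f|_F .
\]

The Fitting summand of $Q'$ on which $f$ is invertible is interior. So it lies in $\cF_b$, and it is zero because $Q'$ is $b$-pure. Thus $f$ is nilpotent, and $(1-g)^n\zeta=0$ for large $n$. Hence $\zeta$ comes from the Fitting summand of $G'$ on which $1-g$ is nilpotent. This summand is interior, and its complement is a direct summand of $G$ with interior quotient. This proves Step 1.

\emph{Step 2: the rank can be lowered.} Put $U=G^\flat$. By Step 1 and \eqref{ext}, $\chi(wU,M_w)\ge0$ for all $w$. On the other hand $\mu_\Delta(P)\ge\mu_\Delta(V)$, so \eqref{RR} and Lemma \ref{sign} give
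\[
\chi(U,m)\le\chi(P,m)\le\frac{\rk P}{\rk V}\,\chi(V,m)\le0 .
\]
Therefore $\RHom(wU,M_w)=0$ for all $w$. By duality $\Hom(M_w,G_w^\flat)=0$. So $G_w^\flat$ is torsion free and $G_w=G_w^\flat\oplus M_w$.

The map $wU\to wY$ lands in $G_w$ and has zero component in $M_w$. It is generically injective, so it is an isomorphism onto $G_w^\flat\cong wU$. Hence $w(Y/U)$ is an extension of $Q_w$ by $M_w$. The sheaf $Y/U$ is $b$-pure, and it is rigid by Mukai's lemma. It satisfies all our hypotheses and has smaller rank, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{top}.}

For $p\le k\le q$ consider the following condition on the pair $(X,b)$:
\[
(\mathrm C_k)\qquad X\in\D_b^{\ge p},\qquad\tau_{\le k}X\in\D_b^{\le k},\qquad\cH^l(X)\text{ is $b$-pure for }l>k .
\]
It implies $X\in\D_b^{\le q}$. By Lemma \ref{flop} it is preserved by chains, which commute with the truncations $\tau_{\le l}$ of $X$ for $l\ge k$. Apply Lemma \ref{vanish} to $\tau_{\le l-1}X\to\tau_{\le l}X\to X$ for $l=q,q-1,\dots,k+1$. We find that $(\mathrm C_k)$ implies
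\begin{equation}\label{orth}
\RHom(w\cH^l(X),M_w)=0\qquad\text{for all $l>k$ and all $w$.}
\end{equation}

\emph{Step 1: $(\mathrm C_q)$ holds for some parameter.} If all $b\cdot C$ are large, then $X\in\D_b^{\ge p}$, because $M$ is pure. The class
\[
\cU=\{F[1]:\ F\in\cF_b,\ \Hom(F,M)=0\}
\]
is closed under quotients and extensions in $\cA_b$. If $\cU_c\subset\cU$, then $\cB_c=\cA_c$ by \eqref{char}. Hence $\cT_b\subset\cT_c$ and $\Hom(\cT_c,M)=0$. The first condition bounds each $c\cdot C$ from above. The second bounds it from below, because $M$ contains a line bundle on $C$ by Lemma \ref{nef}.

By Lemma \ref{class}, $\cU=\cU_c$ for some $c$. Then every nonzero sheaf in $\cF_c$ has a nonzero map to $M$. But $\Hom(\cH^q(X),M)=0$ by \eqref{star}. So $\cH^q(X)$ has no nonzero quotient in $\cF_c$, and $(X,c)$ satisfies $(\mathrm C_q)$.

\emph{Step 2: if $k>p$, we can pass from $(\mathrm C_k)$ to $(\mathrm C_{k-1})$.} Let $G_0$ be the largest subsheaf of $\cH^k(X)$ in $\cT_b$. Put
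\[
Y_k=\cH^k(X)/G_0,\qquad Y=Y_k\oplus\bigoplus_{l>k}\cH^l(X).
\]
These sheaves are $b$-pure. Consider the class
\[
\cU=\{A\in\cA_b:\ \Hom^{p+1}(A,X)=\Hom^1(A,Y)=0\}.
\]
It is closed under quotients and extensions, since $\Hom^p(\cA_b,X)=\Hom(\cA_b,Y)=0$.

In \eqref{straight} we may take $w$ from a fixed finite set of chains. If $\cU_c\subset\cU$, then $\Hom(\cT_{wc},M_w)=0$, and as in Step 1 the set of such $c$ is bounded. So $\cU=\cU_c$ for some $c$. After applying a chain we may assume that
\[
\cT_b\subset\cT_c,\qquad\cU=(\cT_c\cap\cF_b)[1].
\]
Now $(X,c)$ satisfies $(\mathrm C_k)$, and $Y$ is $c$-pure. In the rest of this step, chains are taken at $c$.

Let $X'$ be the fibre of $\tau_{\le k}X\to Y_k[-k]$. Lemma \ref{vanish}, applied to $X'\to\tau_{\le k}X\to X$, together with \eqref{orth}, gives
\begin{equation}\label{orthY}
\RHom(wY,M_w)=0\qquad\text{for all }w .
\end{equation}
Let $F_0$ be the largest quotient of $\cH^{k-1}(X)$ in $\cF_c$, and let $X''$ be the fibre of $\tau_{\le k-1}X\to F_0[1-k]$. The object $A=\Cone(X''\to X')[k]$ has $\cH^{-1}(A)=F_0$ and $\cH^0(A)=G_0$. So it lies in $\cA_c$, and Lemma \ref{vanish} gives $\Hom^1(wA,M_w)=0$ for all $w$. If $A=0$, then $(X,c)$ satisfies $(\mathrm C_{k-1})$.

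Suppose $A\ne0$, and let $\Sigma$ be a simple quotient of $A$ in $\cA_c$. It is a quotient sheaf of $G_0$ or lies in $\cF_c[1]$. In both cases $\Sigma\in\cA_b$. We show that $\Sigma\in\cU$. This is a contradiction, because $\cU\subset\cT_c[1]$.

Choose $w$ with $c_1(w\Sigma)\cdot C\ge0$ for all $C\in J$. Then $-c_1(w\Sigma)$ is effective and nonzero, so $w\Sigma=F[1]$ for a sheaf $F$. We have
\[
\Hom^{p+1}(\Sigma,X)=\Hom(F,M_w)=\Hom^1(w\Sigma,M_w)\subset\Hom^1(wA,M_w)=0 .
\]
By Lemma \ref{nef},
\[
\chi(F,M_w)=c_1(w\Sigma)\cdot(c_1(M_w)-\Delta)>0 .
\]
Hence $\Ext^2(F,M_w)\ne0$, that is, $\Hom(M_w,F)\ne0$. A nonzero map $F\to wY$ would be injective by Lemma \ref{length}. It would then give $\Hom(M_w,wY)\ne0$, contrary to \eqref{orthY} and duality. So $\Hom^1(\Sigma,Y)=0$, and $\Sigma\in\cU$.

\emph{Step 3: $(\mathrm C_p)$ is impossible.} By \eqref{orth}, every map $\cH^p(wX)\to M_w$ extends to a map $wX\to M_w[-p]$. By \eqref{star} it is zero. For $p<0$ this is absurd, since $\cH^p(X)=M\ne0$. For $p=0$ the sheaf $\cH^0(X)$ contradicts Lemma \ref{last}.

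This proves Proposition \ref{top}, and with it Theorem \ref{untwist}. \qed

\section{Constructibility of Exceptional Collections.}

\subsection{Statement of the Main Theorem.}

Put $n=\rk K_0(S)=\rho(S)+2$. We use the following known results.
\begin{enumerate}
\item On del Pezzo surfaces \cite{KO} and on $\mathbb F_2$ \cite{IOU}, every exceptional collection extends to a full one, and any two full collections are related by a mutation.
\item If $\pi\colon S\to S'$ contracts a $(-1)$-curve $e$, then $\D(S)=\langle\cO_e(-1),\pi^*\D(S')\rangle$ \cite{O}.
\item Every rational surface has a full exceptional collection of line bundles \cite[Theorem 5.6]{HP1}.
\item Every exceptional collection of length $n$ on $S$ has a mutation with three or four members of rank $\pm1$ and all other members of rank zero. This numerical result is due to Perling \cite{P}; see \cite[Theorem 5.8]{Kuz}.
\end{enumerate}
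Recall also that a full collection $(G_1,\dots,G_n)$ mutates to $(G_2,\dots,G_n,G_1(E))$. Hence tensoring a full collection with $\cO(\pm E)$ is a mutation.

\begin{thm}\label{main}
Let $S$ be a smooth complex projective rational surface with a reduced irreducible anticanonical curve.

1. Every exceptional collection in $\D(S)$ is a subcollection of a full exceptional collection.

2. Every exceptional collection of length $n$ is full, and any two such collections are related by a mutation.

Thus every exceptional collection in $\D(S)$ is constructible.
\end{thm}

The proof is by induction on $\rho(S)$. Every smooth rational curve on $S$ has square at least $-2$. So for $\rho(S)\le2$ the surface is $\PP^2$, $\mathbb F_0$, $\mathbb F_1$ or $\mathbb F_2$, and result 1 applies.

From now on $\rho(S)\ge3$. Let $\pi\colon S\to S'$ contract any $(-1)$-curve $e$. The curve $\pi(E)$ is integral and anticanonical, so the theorem holds on $S'$.

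\subsection{Collections of Bundles.}

\begin{lem}\label{orbit}
Every exceptional collection containing a sheaf $\cO_e(a)$ extends to a full one. The full collections containing such a sheaf lie in a single mutation orbit $\Omega_e$. This orbit is stable under tensoring with line bundles.
\end{lem}

\begin{proof}
Move $\cO_e(a)$ to the first place by mutating the preceding members. Tensor with a power of $\cO(E)$ to make $a=-1$. The other members now come from $S'$, and the theorem for $S'$ gives the first two assertions. The third follows from the second.
\end{proof}

Call a collection \emph{$e$-constructible} if it is a subcollection of an element of $\Omega_e$. This property passes to subcollections and mutations, and is preserved by tensoring with line bundles. As in \cite[Lemma 3.3.1]{K}, it passes from $(G_1,\dots,G_k)$ to $(G_2,\dots,G_k,G_1(E))$: place the collection at the start of a full one and mutate $G_1$ to the end.

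\begin{prop}\label{bundles}
Every exceptional collection of bundles is $e$-constructible.
\end{prop}

\begin{proof}
By Lemmas \ref{sort} and \ref{unique}, it suffices to treat $\tau(F)$ for a superrigid bundle $F$. Let $H$ be the pullback of an ample divisor on $S'$. Put $d=H\cdot E>0$ and $\delta(F)=\mu_H^+(F)-\mu_H^-(F)$. We use induction on $\lfloor\delta(F)/d\rfloor$.

\emph{Suppose $\delta(F)<d$.} Since $H\cdot e=0$, we have $\Hom(F(-e),F(-E))=0$. By duality $\Ext^2(F,F(-e))=0$, so $F|_e$ is rigid on $e$. After tensoring with a line bundle, $F|_e=\cO_e(-1)^{\oplus a}\oplus\cO_e^{\oplus a'}$. Following \cite{KO,K}, consider the sequence
\[
0\to G\to F\to\cO_e(-1)^{\oplus a}\to0 .
\]
The bundle $G$ satisfies $\RHom(G,\cO_e(-1))=0$, so $G=\pi^*G'$ for a bundle $G'$ on $S'$. It is superrigid. Indeed, $F(-e)\subset G\subset F$ gives $\Hom(G,G(-E))=0$, and
\[
\Ext^1(G,G)=\Ext^1(G,F)\subset\Ext^2(\cO_e(-1),F)^{\oplus a}=0,
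\]
because $\Hom(F,\cO_e(-2))=0$.

The collection $(\cO_e(-1),\pi^*\tau(G'))$ exists by Theorem \ref{exist} and is $e$-constructible by Lemma \ref{orbit}. It filters $F$, with the first member omitted if $a=0$. By Lemmas \ref{resort} and \ref{unique}, $\tau(F)$ is $e$-constructible.

\emph{Suppose $\delta(F)\ge d$.} Take the cut $0\to G\to F\to Q\to0$ of Lemma \ref{slopecut} with $\lambda=\mu_H^+(F)-d$. By Lemma \ref{cut} and Serre duality, the collection
\[
\sigma=(\tau(G)(-E),\ \tau(Q))
\]
is exceptional. By Lemma \ref{unique}a), the Harder--Narasimhan slopes of its members lie between the extreme slopes of $G(-E)\oplus Q$. Lemma \ref{sort} gives a superrigid bundle $F'$, an iterated extension of these members, such that $\tau(F')$ is a mutation of $\sigma$.

The bounds of Lemma \ref{slopecut} show that $\mu_H^+(F')\le\lambda$, and that $\mu_H^-(F')>\lambda-d$ or $\mu_H^-(F')\ge\mu_H^-(F)$. Hence
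\[
\delta(F')<d\qquad\text{or}\qquad\delta(F')\le\delta(F)-d .
\]
By induction $\sigma$ is $e$-constructible, and therefore so is $(\tau(Q),\tau(G))$. The latter collection filters $F$. We conclude again by Lemmas \ref{resort} and \ref{unique}.
\end{proof}

A full collection of line bundles therefore lies in $\Omega_e$ for every $(-1)$-curve $e$. So all these orbits coincide; we denote them by $\Omega$.

\begin{lem}\label{stable}
The group $\Gamma$ preserves $\Omega$.
\end{lem}

\begin{proof}
Let $C$ be a $(-2)$-curve. The Picard lattice is unimodular, so some line bundle has degree one on $C$. Conjugating by its powers, we reduce to $T=T_{C,-2}$.

By Proposition \ref{bundles}, there is a collection in $\Omega$ which begins with the exceptional pair $(\cO,\cO(C))$. The sheaf $\cO_C(-2)=\cO(C)/\cO$ lies in the category generated by this pair. So $T$ preserves this category and fixes the other members. Also $T\cO=\cO(C)$. Hence $T$ acts on the collection by a mutation of its first pair. Autoequivalences commute with mutations, so $T\Omega=\Omega$.
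\end{proof}

\subsection{Proof of the Main Theorem.}

We begin with statement 2. Let $\sigma$ have length $n\ge5$. By result 4 we may assume that it has a member of rank zero. By Theorem \ref{untwist}b), there is $\beta\in\Gamma$ such that $\beta\sigma$ contains a line bundle on a $(-1)$-curve. By Lemma \ref{orbit}, $\beta\sigma$ is full and lies in $\Omega$. By Lemma \ref{stable}, $\sigma\in\Omega$.

Now let $\sigma$ be any exceptional collection. Mutations and autoequivalences do not affect whether it extends to a full one, so we may assume that it is sorted. If it has a member of rank zero, we conclude by Theorem \ref{untwist}b) and Lemma \ref{orbit}.

Otherwise, let $X$ be the superrigid object attached to $\sigma$ by Lemma \ref{sort}. Its restriction to $E$ is a bundle. By Theorem \ref{untwist}a), after twisting $\sigma$ we may assume that $X$ is a bundle. By Proposition \ref{bundles} there is a full collection of the form $(\tau(X),\tau')$. The direct summands of $X$ generate $\langle\sigma\rangle$, so $\langle\sigma\rangle\subset\langle\tau(X)\rangle$. Hence $(\sigma,\tau')$ is an exceptional collection.

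It remains to compare lengths. Let $m$ members of $\sigma$ restrict to a given stable bundle $W$. Since $X$ is filtered by the sorted collection $\sigma$, the summand of $X|_E$ built from $W$ corresponds to a $\CC[[t]]$-module killed by $t^m$. By Lemma \ref{unique}c), at most $m$ members of $\tau(X)$ restrict to $W$. Thus $\sigma$ is at least as long as $\tau(X)$. The collection $(\sigma,\tau')$ therefore has length $n$, and it is full by statement 2. \qed

\end{document}
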